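\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{float}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{\hat d}
\newcommand{\bu}{\bar u}
\newcommand{\bz}{\bar z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\mis}{\mathrm{mis}}

\begin{document}

\title{Stochastic clustering with hard capacities and matroid constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

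\begin{abstract}
We study clustering, and lotteries over clusterings, when each center can serve at most $u$ clients and the centers must form a base of a matroid. We give a constant-factor approximation for matroid median with uniform hard capacities. It violates no constraint, allows a lower bound on the cluster sizes as well, and loses nothing on opening costs. Even when the matroid only bounds the number of centers by $k$, the best published ratio is $O(\log k)$. As a consequence, any target lottery can be matched in polynomial time by a lottery that is feasible in every outcome, opens every facility with \emph{exactly} the target probability, and increases the expected cost of each of $m$ groups of clients by a factor $O(m)$. The factor is $O(\log m)$ when the groups have equal targets. The main tool is a structure theorem which replaces a capacitated demand by an average of integer demands.
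\end{abstract}

\section{Introduction}
In a clustering problem we have a set $\C$ of clients, a set $\F$ of facilities and a metric $d$ on $\C\cup\F$. We open a set $S\subseteq\F$ and assign each client $j$ to a facility $\sigma(j)\in S$. Harris, Li, Pensyl, Srinivasan and Trinh \cite{HLPST} proposed to answer with a \emph{lottery}, that is, a distribution over solutions, and asked how closely an efficient algorithm can match a target lottery. For expected distances they reduced this question to weighted $k$-median, whose approximation threshold is now known to be $1+2/e$ \cite{OAI}.

In their model a facility can serve any number of clients, and the only constraint on $S$ is its size. Here a \emph{solution} is a pair $(S,\sigma)$ in which $S$ is a base of a given matroid on $\F$ and no facility receives more than $u$ clients. There are three reasons to want this model.

\smallskip\noindent\textbf{Limited service.} A server or a clinic can handle only so many users, and this limit has to hold in each outcome of a lottery. It also changes the problem. The natural linear program has an unbounded integrality gap, and a constant-factor approximation has been a long-standing open problem even for capacitated $k$-median \cite{Li15,DL26}.

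\smallskip\noindent\textbf{Representative centers.} When centers are people or sites of several types, one may require a quota of each type. This is a matroid constraint.

\smallskip\noindent\textbf{Fairness on both sides.} Being opened can be a benefit or a burden to a facility. A lottery lets us prescribe the probability of this event, together with the expected cost of each group of clients.

\subsection{Our contributions and overview}
Our two results for clustering are proved in Section~\ref{sec:apps}. The first concerns a single solution. Given opening costs $f$ and bounds $u_0\le u$ on the cluster sizes, we find a feasible solution with
$$
f(S)+\frac1\alpha\sum_{j}d(j,\sigma(j))\ \le\ \min_{(S^*,\sigma^*)}\Bigl(f(S^*)+\sum_j d(j,\sigma^*(j))\Bigr),
$$
where $\alpha$ is an absolute constant. The second concerns lotteries. Suppose that some lottery opens each facility $i$ with probability $y_i$ and gives each of $m$ groups of clients expected total distance at most $t_h$. We construct an explicit lottery with the same opening probabilities and with expected total distances at most
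$$
O\bigl(\min\{m,\ 1+\log(m\,t_{\max}/t_{\min})\}\bigr)\cdot t_h .
$$

Both results come from the following idea. Measure demand in units of the capacity. If the demand at each point were an integer, the problem would be a matching problem, and matchings combine well with matroids. We show that a general demand can be replaced by an average of integer demands which still fit the fractional solution, unless that solution violates an inequality that we can find.

In Section~\ref{sec:quiet}, we show that a vector which is small on every ball cannot hide an integer vector. This gives valid inequalities in regions where the fractional solution moves little demand. In Section~\ref{sec:decomp}, we cut the whole instance into such regions at a constant total loss. In Section~\ref{sec:roundup}, we use the regions to round the demand up to an integer vector. In Section~\ref{sec:average}, we round the resulting spare capacity, which proves the structure theorem. In Section~\ref{sec:network}, we choose the centers with one flow computation.

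We should be clear about what is not achieved. Our constants are very large, and the capacities are uniform. If every client is its own group, our lottery loses a logarithmic factor; we do not know whether a constant is possible there, as it is without capacities.

\subsection{Related work}
For capacitated $k$-median, constant ratios are known if the capacities or the number of centers may be violated. The violation was a constant factor in \cite{CGTS}, and was reduced to $1+\epsilon$ in \cite{Li15,Li16,BRU,DL16,DL26}. Without violation, the best published ratio is $O(\log k)$, by tree embedding; see \cite{ABMMW,DL26}. Matroid median without capacities has constant-factor approximations \cite{KKNSS,KLS}. We know of no constant ratio for the two constraints together. For simultaneous lower and upper bounds, see \cite{GGD}.

Several of our ingredients are borrowed. The round-or-cut method goes back to \cite{CFLP}, and was used for capacities in \cite{ASS,Li15}. Inequality~(\ref{eq:cutset}) below is a relative of the rectangle inequalities of \cite{Li15}, and the clusters of Section~\ref{sec:average} resemble the black components of \cite{Li16,DL16}. Section~\ref{sec:decomp} combines ball selection in the style of \cite{MP} with moat growing in the style of \cite{GW}. The passage from weighted problems to lotteries follows \cite{HLPST,CV}.

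\subsection{Notation}
Let $V$ be the set of distinct locations of clients and facilities. For $S\subseteq\F$, the vector $z_S\in\Z^V$ counts the open facilities at each location. We write $a(X)=\sum_{x\in X}a_x$, and $a^+,a^-$ for the positive and negative parts of $a$. The closed ball is $B(x,t)$, and $\cone_{x,t}(y)=(t-d(x,y))^+$. ``Lipschitz'' means $1$-Lipschitz. All hidden constants are absolute.

For a Lipschitz function $E\ge0$ and a vector $a$, define
$$
N_E(a)=\max_{0\le\psi\le E}\ip\psi a,\qquad\qquad \|a\|_E=\max_{|\psi|\le E}\ip\psi a,
$$
where $\psi$ ranges over Lipschitz functions. By duality, $N_E(a)$ is the least cost of shipping $a^+$ into $a^-$, where $a^-$ need not be filled and a unit at $x$ may instead \emph{exit} at cost $E(x)$. There is an integral optimal plan when $a$ is integral. Likewise $\|a\|_E$ is the least cost of a flow with divergence $a$, allowing exits of either sign. We write $N(a)$ and $\|a\|$ when there are no exits. All these quantities are subadditive in $a$, and $N_E$ is monotone in $a$. If $\rho$ counts the clients at each location divided by $u$, then $u\,N(\rho-z_S)$ is the cost of the best capacitated assignment to $S$.

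Throughout Sections~\ref{sec:quiet}--\ref{sec:average} we fix a \emph{demand} $\rho\in\R^V$, a \emph{traffic} $c\ge0$ on unordered pairs of points, and a \emph{waste} $w\in\R_{\ge0}^V$. We also fix a number $B>0$ with $B\ge\sum c_{xy}d(x,y)$, and we set $\delta=10^{-5}$. A pair $(c^*,w^*)$ is \emph{integral} if, for some $z^*\in\Z^V$, the vector $\rho+w^*-z^*$ is the divergence of a flow bounded by $c^*$. A linear inequality is \emph{valid} if every integral pair satisfies it. A \emph{cut} is a valid inequality that $(c,w)$ violates.

\subsection{Some useful subroutines}
We use two standard facts.

\begin{proposition}[\cite{GLS}, Chapter 6]\label{prop:ellipsoid}
Let $P$ be a nonempty polytope whose vertices have polynomial encoding length. Suppose that a polynomial-time routine, given a point, either separates it from $P$ or stops. Then the ellipsoid method finds in polynomial time a point at which the routine stops.
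\end{proposition}

\begin{proposition}[\cite{EG,GLS}]\label{prop:flow}
Consider a network with integer supplies, demands and arc bounds, and with one terminal arc for each element of a matroid. The flows whose values on the terminal arcs lie in the base polytope form an integral polyhedron. An integral flow of minimum cost can be found in polynomial time.
\end{proposition}

\section{Regions with little traffic}\label{sec:quiet}
Call a vector $r$ \emph{quiet below $E$} if $N_{\cone_{x,t}}(r)\le t/32$ for all $x$ and all $0<t\le8E(x)$.

\begin{lemma}\label{lem:mask}
In any finite metric space, let $E\ge0$ be Lipschitz, let $r$ be quiet below $E$, and let $G$ be an integer vector. Then $N_E(G)\le4N_E(G-r)$.
\end{lemma}
\begin{proof}
Let $\nu=N_E(G)$, and fix an optimal function $\phi$ and an optimal integral plan. Each positive unit $p$ either goes to its own negative unit $q(p)$ at cost $L_p=d(p,q(p))$, or exits at cost $L_p=E(p)$. By complementary slackness, $\phi(p)-\phi(q(p))=L_p$ in the first case, $\phi(p)=L_p$ in the second, and $\phi=0$ at unused negative units.

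A \emph{chain} from $x$ is a sequence $p_1,\dots,p_n$ of distinct positive units, of which only the last may exit. Its length is $L=\sum_iL_{p_i}$ and its gap is $D=d(x,p_1)+\sum_{i<n}d(q(p_i),p_{i+1})$. Following the chain shows that $\phi(x)\ge L-D$. Let $\psi(x)$ be the maximum of $0$ and of $L/2-D$ over all chains from $x$. Then $\psi$ is Lipschitz and $0\le\psi\le\phi/2$.

If $p$ exits, then $\psi(p)\ge L_p/2$. Otherwise $\psi(p)\ge\psi(q(p))+L_p/2$. To see this, put $p$ in front of a best chain from $q(p)$. If that chain already contains $p$, then the part leading to $p$ has length $L'$ and gap $D'\ge L'+L_p$, by the same calculation with $\phi$. Deleting that part therefore gains at least $L_p/2$. It follows that $\ip\psi G\ge\nu/2$.

For each $x$ with $\psi(x)>0$, fix a best chain, of length $L(x)$. Its gap is less than $L(x)/2$. So $L(x)\le2E(x)$, and its positive units lie within distance $3L(x)/2$ of $x$. Scan these chains by decreasing length, and keep each one that shares no unit with a chain kept earlier. Let $x_1,x_2,\dots$ be their starting points and let $t_i=4L(x_i)$. Then $t_i\le8E(x_i)$ and $\sum t_i\le4\nu$. Every other chain shares a unit with a kept chain that is at least as long, so $\psi\le\max_i\cone_{x_i,t_i}$.

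Let $E_i$ be the maximum of the first $i$ cones, with $E_0=0$. Then $\psi$ is the sum of the functions $\min(\psi,E_i)-\min(\psi,E_{i-1})$. The $i$th of them is $2$-Lipschitz and lies between $0$ and the $i$th cone. So $\ip\psi r\le2\sum t_i/32\le\nu/4$, and hence $N_E(G-r)\ge\ip\psi{G-r}\ge\nu/4$.
\end{proof}

We will apply this after merging points. A \emph{piece} is a family $K$ of disjoint subsets of $V$, called \emph{nodes}, with an arbitrary metric $\hd$ on $K$. We sum $\rho,w,c$ over nodes, and we take balls, cones and norms in $(K,\hd)$. The space $V$ is itself a piece. For a Lipschitz function $E\ge0$ on $K$, put
$$
c[E]=\sum_{\{v,v'\}\subseteq K}c_{vv'}\min\{\hd(v,v'),E(v)+E(v')\}+\sum_{v\in K}c\bigl(v,V\setminus\textstyle\bigcup K\bigr)E(v).
$$
An integral pair satisfies $\|\rho+w^*-z^*\|_E\le c^*[E]$ on every piece, as one sees by extending $\psi$ by zero.

\begin{corollary}\label{cor:valid}
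Let $z$ be an integer vector on a piece and let $r=\rho-z$. The following inequalities are valid:
\begin{align}
N_E(r)&\le5c^*[E]+4\ip E{w^*}&&\text{if $r$ is quiet below $E$},\label{eq:plus}\\
N_E(-r)&\le5c^*[E]+\ip E{w^*}&&\text{if $-r$ is quiet below $E$}.\label{eq:minus}
\end{align}
\end{corollary}
\begin{proof}
Let $G=z^*-z$. Then $N_E(r-G)\le c^*[E]$ and $N_E(G-r)\le c^*[E]+\ip E{w^*}$. Apply Lemma~\ref{lem:mask} to the first term in each of $N_E(r)\le N_E(G)+N_E(r-G)$ and $N_E(-r)\le N_E(-G)+N_E(G-r)$.
\end{proof}

\begin{proposition}\label{prop:piece}
Let $g\ge0$ be Lipschitz on a piece $K$, and suppose that $c[\cone_{x,t}]\le\delta t$ whenever $t\le g(x)/200$. In polynomial time we can find either a cut, or an integer vector $z$, a vector $p$ with $-w\le p\le4w$, and a set $W\subseteq K$, such that
$$
\|\rho-z-p\|_g=O\Bigl(c[g]+\sum_{a\in W}g(a)\Bigr).
$$
The nodes $a\in W$ are centers of disjoint balls, each of radius at most $g(a)/200$ and waste more than $\delta$.
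\end{proposition}
\begin{proof}
For each $x$, take the smallest ball around $x$ with waste more than $\delta$, if there is one of radius at most $g(x)/200$. Choose a maximal disjoint family of these balls by increasing radius, and let $W$ be its set of centers. Let $g'=\min(g,\hd(\cdot,W))/200$. For $t\le g'(x)$ we have both $c[\cone_{x,t}]\le\delta t$ and $\ip{\cone_{x,t}}w\le\delta t$.

Let $r$ be $\rho$ minus its nearest integer vector. For all $x$ and all powers of two $t\le g'(x)$, test whether $N_{\cone_{x,t}}(\pm r)\le t/64$. When $t$ is below all distances in $K$, the test says that $|r_x|\le1/64$. If this fails, then $c^*[\cone_{x,t}]+tw^*_x\ge t|r_x|$ is a cut. So only polynomially many tests remain. If one fails, take a failing test with the least $t$, and let $E=\cone_{x,t}/32$. The tests with smaller radius show that $r$ and $-r$ are quiet below $E$. The left side of (\ref{eq:plus}) or (\ref{eq:minus}) exceeds $t/2048$, while the right side at $(c,w)$ is at most $9\delta t$. So we have a cut.

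If all tests pass, then $r$ and $-r$ are quiet below $g'/16$. Minimize $\|r-p\|_{g'}$ over $-w\le p\le4w$. By duality, the minimum equals $\ip\psi r-4\ip{\psi^+}w-\ip{\psi^-}w$ for some Lipschitz $\psi$ with $|\psi|\le g'$. Check (\ref{eq:plus}) for $E=\psi^+/16$ and (\ref{eq:minus}) for $E=\psi^-/16$. If neither is a cut, then the minimum is at most $160\,c[g]$.

At $200$ times the cost, each exit of the optimal flow either pays $g$ or travels to $W$. At each $a\in W$, move the nearest integer to the collected amount into $z$, and let the remainder exit at cost at most $g(a)$.
\end{proof}

\section{Decomposing the traffic}\label{sec:decomp}
Let $s(x)$ be the least radius for which $w(B(x,s(x)))\ge\delta/2$. If $w(V)<\delta/2$, let $s(x)$ be the diameter of $V$. The function $s$ is Lipschitz, and
\begin{equation}\label{eq:sparse}
w(B(x,t))<\delta/2\qquad\text{for all }t<s(x).
\end{equation}
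Put $g_0=s/100$. Let $\Gamma$ be the complete graph on $V$ with lengths $d$, together with a \emph{root} $o$ joined to each $x$ by an edge of length $g_0(x)$. Then $\|\cdot\|_{g_0}$ is the cost of a flow in $\Gamma$ in which $o$ absorbs any amount.

We will cut $V$ into pieces that satisfy the hypothesis of Proposition~\ref{prop:piece}, and we will \emph{buy} some edges of $\Gamma$. Bought edges can be treated as free. The reason is that we may add an integer to the flow on an edge by changing an integer vector at its endpoints, so no edge needs to carry more than one unit.

\subsection{The algorithm}
Let $s_i=100^is_0$ and $T_i=11s_i$, where $s_0>0$ is very small. We maintain a set of nodes, distances $\hd$, and a \emph{rank} $t_v\in\{T_0,T_1,\dots\}$ for each node. At the start, the points with $s=0$ are merged into $o$, every other point is a node, all ranks (including that of $o$) are $T_0$, and $\hd$ is the edge length in $\Gamma$. Two properties will always hold. The triangle inequality holds whenever the middle point is not $o$. Also $\hd(v,x)\ge t_v$ for all $x\ne v$.

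At \emph{level} $i\ge1$, a node is \emph{small} if its rank is at most $T_{i-1}$, and \emph{big} otherwise. The root counts as small. Define the \emph{reduced length} and the \emph{volume}
$$
\ell(v,v')=\bigl(\hd(v,v')-3t_v-3t_{v'}\bigr)^+,\qquad
\vol(x,t)=\sum_{\{v,v'\}\text{ meeting }B(x,t)}c_{vv'}\min\{\hd(v,v'),t\}.
$$
Let $\gamma(A,x)$ be the least reduced length of a path of small nodes from $A$ to $x$. Set $\delta_1=\delta/400$ and $\delta_2=\delta_1/30000$. Algorithm~\ref{alg:step} grows a set $A$ of nodes, which is divided into components.

\begin{algorithm}[H]
\caption{Finding the next piece}\label{alg:step}
\begin{algorithmic}[1]
\STATE Set $A=\{o\}$.
\FOR{$i=1,2,\dots$}
\STATE Add to $A$, as a new component, each small node outside $A$ with total traffic at least $\delta_1$.
\STATE While some small $x$ has $\hd(x,A)>2s_i$ and $\vol(x,s_i)\ge\delta_1s_i$, add it to $A$ as a new component.
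\STATE While some small $x$ has $\gamma(A,x)\le3s_i$ and $\hd(x,A)>10s_i$, take a path that attains $\gamma(A,x)$ and meets $A$ only at its start. Link the nodes of the path to the component of its start.
\STATE While two components are within distance $30s_i$, link them by a closest pair.
\STATE For each component $Q\not\ni o$ and each $R\in[2s_i,3s_i]$, let $K=\{x\text{ small}:\gamma(Q,x)\le R\}$. If the traffic from $K$ to the small nodes outside $K$ is at most $\delta_2$, \textbf{return} $(K,Q,T_i)$.
\STATE If $s_i$ is at least every rank and every distance to $o$, \textbf{return} the \emph{final piece}. It consists of all nodes other than $o$, with $Q=A$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

After line 6, we have
\begin{equation}\label{eq:near}
\gamma(Q,x)\le3s_i\quad\Longrightarrow\quad\hd(Q,x)\le10s_i\qquad\text{for each component }Q\not\ni o.
\end{equation}
Indeed, every node of the path is within $10s_i$ of $A$ by line 5, consecutive nodes are within $4s_i$ of each other, and components are more than $30s_i$ apart.

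When a piece is returned, we buy the links inside $Q$, discard the other links, and set $g=\hd(\cdot,Q)$ on the piece. If the piece is not final, we \emph{gather} it. This means that we replace $K$ by one node $\kappa$ of rank $T=T_i$, and set
$$
\hd'(\kappa,x)=T+\hd(Q,x),\qquad\hd'(x,y)=\min\{\hd(x,y),\ \hd'(x,\kappa)+\hd'(\kappa,y)\}.
$$
Both properties of $\hd$ are preserved. We then run Algorithm~\ref{alg:step} again from its first line.

Each node has a representative point, and $\kappa$ inherits one from a node of $Q$. To buy a link means to buy a shortest path between the two representatives, with earlier purchases free. Links between nodes other than $o$ use paths that avoid $o$. By induction, $\hd(v,v')$ is at least the length of this path, so it bounds the price of the link. Let $D$ be the metric $d$ with all edges bought for non-final pieces given length zero.

\begin{proposition}\label{prop:geometry}
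Let $x$ be a point of a node $v\neq o$. Then $x$ is within $D$-distance $t_v$ of the representative of $v$. Moreover $t_v\le g_0(x)$ and $\hd(v,o)\le g_0(x)+2t_v$.
\end{proposition}
\begin{proof}
This holds at the start if $s_0$ is small enough. Suppose that $v\in K$ is gathered into $\kappa$ at level $i$. By (\ref{eq:near}), the first distance becomes at most $t_v+10s_i\le T_i$. Since $\hd(Q,o)>30s_i$, we have $\hd(v,o)>20s_i$, and so $g_0(x)>20s_i-2T_{i-1}\ge T_i$. Finally $\hd'(\kappa,o)\le T_i+10s_i+g_0(x)+2t_v\le g_0(x)+2T_i$.
\end{proof}

So there are polynomially many possible ranks. Each gathering replaces nodes by one node of larger rank, and hence the process ends in polynomial time.

\subsection{Analysis}
\begin{proposition}\label{prop:quiet}
Every returned piece satisfies $c[\cone_{x,t}]\le\delta t$ for $x\in K$ and $0<t\le g(x)/200$.
\end{proposition}
\begin{proof}
Here $g(x)=\hd(x,A)>0$, so $x$ has total traffic less than $\delta_1$. If $t<t_x$, then $B(x,t)=\{x\}$ and $\vol(x,t)\le\delta_1t$. Otherwise let $j$ be least with $t\le s_j$. Then $x$ is small at level $j$, the algorithm reached level $j$, and $\hd(x,A)\ge200t>2s_j$. Since line 4 did not add $x$, we get $\vol(x,t)\le\vol(x,s_j)<\delta_1s_j\le100\delta_1t$.

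A pair from $K$ to a big node has length at least $t$, and so does a pair from $B(x,t)$ to $o$ in the final piece. The other pairs leaving $K$ carry traffic at most $\delta_2$. So $c[\cone_{x,t}]\le2\vol(x,t)+\delta_2t\le\delta t$.
\end{proof}

\begin{proposition}\label{prop:amortize}
The following three quantities are $O(B)$: the total length of the bought edges, the sum of $c[g]$ over all pieces, and the sum of $T$ over the non-final pieces.
\end{proposition}
\begin{proof}
Let $\beta=1/40000$, and consider the potential
$$
\Phi=\sum_{\{v,v'\}}c_{vv'}\,\varphi_{vv'}+\beta\delta_2\sum_vt_v,\qquad
\varphi_{vv'}=\ell(v,v')+\beta\bigl(2\max(t_v,t_{v'})-\min(t_v,t_{v'})\bigr).
$$
Note that $\varphi_{vv'}\ge\beta\hd(v,v')/6$. At the start $\Phi=O(B)$, if $s_0$ is small enough.

Suppose that $K$ is gathered at level $i$, with $T=T_i$. Pairs inside $K$ disappear, and $\varphi$ does not increase on pairs outside $K$. Consider a pair from $v\in K$ to $x\notin K$. Since $\hd(Q,v)+3t_v\le T$, its reduced length drops by at least $\min(\ell,T)$. Its rank term drops by at least $\beta T/2$ if $x$ is big, and rises by at most $2\beta T$ if $x$ is small. So $\Phi$ drops by at least $\gain-3\beta\delta_2T$, where
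$$
\gain=\sum_{\text{inside }K}c\,\varphi+\sum_{\text{leaving }K}c\,\min(\ell,T)+\frac{\beta T}2\,c(K,\text{big nodes})+\beta\delta_2\sum_{v\in K}t_v .
$$
We bound three parts of the history of $Q$ in terms of the gain.

\smallskip\noindent\emph{Seeds.} Call a node added in line 3 or 4 a seed. A seed added in line 4 at level $j$ has \emph{size} $\sigma=s_j$, and it claims $c\min(\hd,\sigma)$ from each pair that meets its ball. A seed added in line 3 at level $j$ has rank $T_{j-1}$. Its size is $\sigma=T_{j-1}$, and it claims $c\sigma\le c\,\hd$ from each of its own pairs. Each seed claims at least $\delta_1\sigma$. The balls of the seeds of $Q$ are disjoint and lie in $K$, so each pair is claimed at most four times. Pairs from $K$ to small nodes outside $K$ supply at most $\delta_2\sigma\le\delta_1\sigma/2$ to each seed. So the sizes of the seeds of $Q$ sum to at most $48\,\gain/(\beta\delta_1)$.

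\smallskip\noindent\emph{Survivors.} A survivor is a component $Q'\subseteq Q$ that was tested in line 7 at some level $j<i$, without success. Integrating over $R$ shows that $Q'$ can claim $\delta_2s_j$ from the pairs of small nodes. Each pair supplies $c$ times the length of the part of $[2s_j,3s_j]$ that lies between its two values of $\gamma(Q',\cdot)$. This is at most $c\min(\ell,s_j)$. By (\ref{eq:near}), at most two components claim a given pair at each level.

Suppose that a pair is first claimed at level $j_0$. Then one of its ends $v$ is within $10s_{j_0}$ of a survivor, so $v\in K$. Suppose that $Q'$ claims the pair at a level $j>j_0$. The node $v$ is within $s_j$ of some component of level $j$. If that component is $Q'$, then the other end has $\gamma(Q',\cdot)\ge2s_j$. If not, then the other end is within $10s_j$ of $Q'$, and so it is at least $19s_j$ from $v$. In both cases $\ell\ge s_j$. So the pair supplies at most $6c\min(\ell,T)$ in all. Hence the numbers $s_j$, summed over the survivors, total at most $6\,\gain/\delta_2$.

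\smallskip\noindent\emph{Paths.} Consider a path of line 5 at level $j$, and let $\tau$ be the total rank of its new nodes. Its length is more than $10s_j$ and at most $4s_j+6\tau$, so it is at most $10\tau$. The paths in $Q$ therefore have total length $O(\gain)$.

\smallskip
A link of line 6 at level $j$ costs at most $30s_j$. It can be charged to its own seed of level $j$ or survivor of level $j-1$. So all the links in $Q$ cost $O(\gain)$. Next, $Q$ contains a seed of level $i$ or a survivor of level $i-1$. Thus $\gain\ge\beta\delta_1T/4800$ or $\gain\ge\delta_2T/6600$, and in either case $\gain\ge6\beta\delta_2T$. So $\Phi$ drops by at least $\gain/2$, and $T=O(\gain)$. As $g\le T$ on $K$, we also have $c[g]=O(\gain)$.

For the final piece, use the remaining potential as the gain, and count pairs ending at $o$ as inside. The bounds for the links are unchanged, since we never need to charge the component of $o$. Also $c[g]=O(\Phi)$, because $g\le\hd(\cdot,o)$. Summing over all pieces proves the claim.
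\end{proof}

\section{Rounding the demand up}\label{sec:roundup}
\begin{proposition}\label{prop:residual}
In polynomial time we can find either a cut, or $z^1\in\Z^V$ and $p$ with $-w\le p\le4w$ and $\|\rho-z^1-p\|_{g_0}=O(B)$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:piece} to every piece, and suppose that no cut is found.

We first control the waste that the purchases have brought together. Call a point $x\notin o$ \emph{good} if $D(x,y)\le10g_0(x)$ implies $d(x,y)\le20g_0(x)$, and \emph{bad} otherwise. Let $w'$ be the restriction of $w$ to the bad points. For a bad $x$, the function $\cone_{x,20g_0(x)}$ varies by at least $10g_0(x)$ in total along bought edges. Choose bad points by decreasing $g_0$, so that these cones have disjoint supports. The chosen points have $\sum g_0=O(B)$ by Proposition~\ref{prop:amortize}. Each bad point is within $40g_0(x')$ of a chosen point $x'$ whose value of $g_0$ is at least as large. So (\ref{eq:sparse}) gives $\ip{g_0}{w'}=O(B)$.

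Consider a non-final piece $K$. By Proposition~\ref{prop:geometry}, its points are within $D$-distance $2T\le2g_0(x)$ of each of its points $x$. So either $w(K)<\delta/2$, or all its points are bad. The pieces containing a given point $x$ have distinct ranks $T\le g_0(x)$. Hence
\begin{equation}\label{eq:waste}
\sum_{K\text{ non-final}}T\cdot w(K)=O\Bigl(\sum T+\ip{g_0}{w'}\Bigr)=O(B).
\end{equation}
In such a piece we let $p$ exit as well, and we carry all exits to $Q$ and then along bought edges to the representative of $\kappa$. This costs $O(c[g]+T\,w(K))$. What arrives there is congruent to $\rho(\kappa)$ modulo $1$, as the next piece containing $\kappa$ requires.

In the final piece we keep $p$, and we carry the exits to $Q$ and on to $o$. Consider the ball of a node $a\in W$, and a point $x$ in one of its nodes $v$. We have $g(a)\le2g(v)\le6g_0(x)$. If the ball has two or more nodes, then their ranks are at most its diameter, which is at most $g(a)/100$. So all its points are within $D$-distance $10g_0(x)$ of $x$. Since the ball has waste more than $\delta$, the point $x$ is bad. It follows that $\sum_{a\in W}g(a)=O(\ip{g_0}{w'})=O(B)$. Finally, spread each entry $p_v$ over the points of $v$ in proportion to $w$. This costs $O(B)$ by (\ref{eq:waste}).

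Points with $s=0$ exit for free. Altogether we have an integer vector $z^1$ and a flow in $\Gamma$ with divergence $\rho-z^1-p$ on $V$, of cost $O(B)$ outside the bought edges. Reduce the flow on each bought edge modulo $1$, and adjust $z^1$ accordingly.
\end{proof}

The positive part of $p$ is demand that has not been served. We next show that it can be moved cheaply.

\begin{proposition}\label{prop:deficit}
Either $N_{g_0}(p)=O(B)$, or we can find a cut in polynomial time.
\end{proposition}
\begin{proof}
Write $E=g_0$ and $b=\|\rho-z^1-p\|_E$. Fix an optimal function $\phi$ and an optimal plan for $N_E(p)$. Let $k_x\le p^+_xE(x)$ be the cost that the plan pays for the mass at $x$, so that $\sum k_x=N_E(p)$. Define
$$
\tau(y)=\sum_{x:\,k_x>0}k_x\bigl(2-d(x,y)/E(x)\bigr)^+ .
$$
A point $x$ that contributes to $\tau(y)$ has $E(x)\le2E(y)$ and lies within $4E(y)$ of $y$. By (\ref{eq:sparse}), these points have total $p^+$ at most $2\delta$. So $\tau$ is Lipschitz and $0\le\tau\le E$. We claim that
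\begin{equation}\label{eq:deficit}
N_E(p)\le15(c^*[E]+b)+2\ip\tau{p+w^*}
\end{equation}
is valid. This suffices, because (\ref{eq:sparse}) gives $\ip\tau{p+w}\le5\ip\tau w\le5\delta N_E(p)$.

Take an integral pair, and let $G=z^*-z^1$ and $b^*=c^*[E]+b$. Then $\|p+w^*-G\|_E\le b^*$. By (\ref{eq:sparse}), the vector $-p$ is quiet below $E$. So Lemma~\ref{lem:mask} gives $N_E(-G)\le4N_E(p-G)\le4b^*$. Carrying out an optimal integral plan for $-G$ yields an integer vector $G'\ge0$ with $\|p+w^*-G'\|_E\le5b^*$.

Let $X$ be the support of $G'$ and let $\psi=\min(\phi,d(\cdot,X))$. Then $\ip\psi{G'}=0$, so $\ip\psi p\le5b^*$. The function $\phi-\psi$ is $2$-Lipschitz, lies between $0$ and $E$, and vanishes unless $d(x,X)<E(x)$. Evaluating it along the plan gives
$$
\ip{\phi-\psi}p\le2\sum_{x:\,d(x,X)<E(x)}k_x\le2\ip\tau{G'}\le2\ip\tau{p+w^*}+10b^* .
$$
Adding the two bounds proves (\ref{eq:deficit}).
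\end{proof}

Choose a set $H$ of \emph{hubs} by scanning $V$ in increasing order of $s$, and adding $x$ whenever $d(x,H)>4s(x)$. Then $d(x,H)\le4s(x)$ for all $x$, and $d(h,h')>4\max(s(h),s(h'))$ for distinct hubs. If there are two or more hubs, then each ball $B(h,s(h))$ has waste at least $\delta/2$.

\begin{theorem}\label{thm:roundup}
In polynomial time we can find either a cut, or $\bz\in\Z^V$ and $\bu\ge0$ such that $\bu\le w$ outside $H$ and $\|\rho+\bu-\bz\|=O(B)$.
\end{theorem}
\begin{proof}
Carry out the flow of Proposition~\ref{prop:residual} and then the plan for $N_{g_0}(p)$. Send every exit to the nearest hub, at no more than $400$ times its cost. Let $u'\le p^-\le w$ be the part of $p^-$ that the plan leaves unfilled. We obtain a vector $a$ supported on $H$ with $\|\rho-z^1+u'-a\|=O(B)$. Take $\bz=z^1+\lceil a\rceil$ and $\bu=u'+\lceil a\rceil-a$.
\end{proof}

\section{Replacing a demand by integer demands}\label{sec:average}
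We can now state the structure theorem. An \emph{extension} of $V$ is a metric space containing $V$. Vectors on $V$ are extended by zero.

\begin{theorem}\label{thm:structure}
Suppose that $\rho(V)+w(V)$ is an integer. In polynomial time we can find either a cut, or integer vectors $Z_1,\dots,Z_J$ on an extension of $V$, with weights $\theta_1,\dots,\theta_J$, such that:
\begin{enumerate}
\item[(S1)] The weights are powers of two that sum to one, and each value occurs at most twice.
\item[(S2)] Every $z\in\R^V$ satisfies $N(\rho-z)\le O(B)+3\sum_j\theta_jN(Z_j-z)$.
\item[(S3)] We have $\sum_j\theta_jN(Z_j-\rho-w)=O(B)$.
\end{enumerate}
\end{theorem}

Take $\bz$ and $\bu$ from Theorem~\ref{thm:roundup}. We think of $\bu$ as spare capacity, and we will round it to integer \emph{tokens}. Let $M=6/\delta$ and $t_a=(100M)^at_0$, where $t_2$ is below all distances in $V$. We group the hubs as follows.

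\begin{algorithm}[H]
\caption{Grouping the hubs}\label{alg:group}
\begin{algorithmic}[1]
\STATE Make each hub an active cluster.
\FOR{$a=0,1,\dots$, until two steps after $t_a$ first exceeds $4\,\mathrm{diam}(V)$}
\STATE Call two active clusters adjacent if they are within distance $t_a$.
\STATE While some connected set of active clusters has at least $M$ hubs, merge a minimal such set into one \emph{retired} cluster $I$, and put $t_I=t_a$.
\STATE Merge each remaining connected component into one active cluster.
\ENDFOR
\end{algorithmic}
\end{algorithm}

The \emph{clusters of step $a$} are those that retire at step $a$ and those that are active after it. Each has fewer than $2M$ hubs and diameter at most $2Mt_a$. The active ones are more than $t_a$ apart. An active cluster is \emph{isolated} if it is also more than $t_a$ from every retired cluster.

Assign each point to a nearest hub. For a cluster $Q$, let $Q[r]$ be the set of points that are assigned to $Q$ and lie within distance $r$ of $H$. For $j\ge1$, define
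$$
n_j(Q,r)=\Bigl\lfloor\bu(Q[r])+2^{-j}\,\frac{|Q|}{2M}\Bigr\rfloor .
$$
This quantity is monotone in $r$ and superadditive in $Q$. For each cluster $Q$ of step $a$, add a new \emph{pendant} point at distance $(2M+1)t_a$ from one hub of $Q$. For $a=0$, use the hub itself. In \emph{scenario} $j$, we put enough tokens on this point that $Q$ and its subclusters of earlier steps hold $n_j(Q,t_a/4)$ tokens in total. Let $Y_j$ be the vector of all tokens, and set $Z_j=\bz-Y_j$ and $\theta_j=2^{-j}$. The vectors $Z_j$ are all equal from some polynomial index $J$ onward. Merging those gives (S1).

Below, for a set $X=Q[r]$, we let $\lambda\in(0,1]$ be the number for which $\bu(X)+\lambda$ is an integer.

\begin{proposition}
Property (S2) holds.
\end{proposition}
\begin{proof}
We have $n_j(Q,r)=\lfloor\bu(X)\rfloor$, except that it is one larger when $2^{-j}|Q|/2M\ge\lambda$. Those indices $j$ have $2^{-j}\ge\lambda$, so their total weight is at most $1-\lambda$. Hence $\sum_j2^{-j}n_j(Q,r)\le\bu(X)$. The sets $Q[t_a/4]$ form a laminar family. Working from the smallest sets upward, we can therefore ship the average token vector $\sum_j\theta_jY_j$ into $\bu$, with each pendant point using only its own set.

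Now average the optimal plans for $N(Z_j-z)$, and forward into $\bu$ whatever reaches a token. Forwarding a unit costs at most twice the length of its pendant edge, which the unit has already crossed. So $N(\bz-\bu-z)\le3\sum_j\theta_jN(Z_j-z)$, and the claim follows from Theorem~\ref{thm:roundup}.
\end{proof}

For (S3), define $\mis_j(Q,r)=\bigl(\bu(Q[r])-w(Q[r])-n_j(Q,r)\bigr)^+$. This is always less than $1$.

\begin{proposition}\label{prop:route}
For every $j$, we have
$$
N(\bu-w-Y_j)=O\Bigl(\sum_a\ \sum_{Q\text{ isolated at step }a}\ \int_{t_a/8}^{t_a/4}\mis_j(Q,r)\,dr\Bigr).
$$
\end{proposition}
\begin{proof}
The \emph{deficits} $(\bu-w)^+$ all lie at hubs. The \emph{supplies} are $(w-\bu)^+$ and the tokens. We serve the deficits step by step. At step $a$, each cluster $Q$ of that step first uses the remaining supplies in $Q[t_a/4]$ and its own remaining tokens.

Suppose that $Q$ retires at this step. Each of its hubs $h$ is within $t_a$ of another hub, so $B(h,s(h))\subseteq Q[t_a/4]$. Its supplies thus exceed its deficits by at least $M\delta/2-1=2$. So $Q$ is fully served, and has two units to lend.

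Suppose instead that $Q$ is active, and contains a cluster that was not isolated at step $a-1$. Then $Q$ \emph{borrows} whatever it still needs. Its lender is a cluster $I$ that retired before step $a$ and minimizes $d(Q,I)-t_I$. Since some such cluster is within $t_{a-1}$ of $Q$, we have $d(Q,I)\le2t_{a-1}$.

We check that no cluster $I$ lends more than two units. Suppose that a borrower from $I$ later becomes part of a retired cluster $I'$. Then $d(Q',I')-t_{I'}<d(Q',I)-t_I$ for every $Q'$, so $I$ is never chosen after that step. Until then, the active cluster containing the borrower is the only active cluster close enough to borrow from $I$. So the borrowers from $I$ form a nested sequence, plus at most one more cluster. When a cluster $Q$ borrows at step $a$, its own supplies are exhausted. The total borrowed by $Q$ and its subclusters is then $\mis_j(Q,t_a/4)<1$. This proves the bound.

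Every deficit is served by the end. This is clear if some cluster retires. Otherwise the last cluster has $Q[t_a/4]=V$. Then $\bu(V)-w(V)$ is an integer, because $\rho(V)+\bu(V)$ and $\rho(V)+w(V)$ are integers. So it is at most $\lfloor\bu(V)\rfloor$.

Steps $0$, $1$ and $2$ cost nothing, and a unit served at step $a+2$ travels a distance $O(t_a)$. Such a unit was unserved after step $a+1$. So it lay in an active cluster $Q'$ all of whose subclusters $Q$ of step $a$ were isolated. The amount unserved in $Q'$ is at most $\mis_j(Q',t_{a+1}/4)$. This is at most $\sum_Q\mis_j(Q,r)$ for every $r\le t_a/4$, since $n_j$ is superadditive and $\bu\le w$ outside $H$. Averaging over $r$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
It remains to prove (S3). Let $c^0$ be the traffic of a flow of cost $O(B)$ with divergence $\rho+\bu-\bz$. Consider a set $X=Q[r]$ that occurs in Proposition~\ref{prop:route}, and let $\partial X$ be the set of pairs leaving it. For an integral pair, the number $\lambda+w^*(X)$ is within $(c^*+c^0)(\partial X)$ of an integer. So the inequality
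\begin{equation}\label{eq:cutset}
(c^*+c^0)(\partial X)\ge\lambda\bigl(1-\lambda-w^*(X)\bigr)
\end{equation}
is valid. There are polynomially many such sets, so we may assume that $(c,w)$ satisfies all these inequalities.

Now $\mis_j(Q,r)$ is zero unless $2^{-j}<2M\lambda$, and it never exceeds $(1-\lambda-w(X))^+$. Therefore
$$
\sum_j2^{-j}\,\mis_j(Q,r)\le4M\,(c+c^0)(\partial X).
$$
Since $Q$ is isolated and $r\le t_a/4$, a pair $xy$ leaves $X$ only if $r$ lies between $d(x,H)$ and $d(y,H)$, or if $d(x,y)\ge r$. It leaves at most two such sets for each $r$. The ranges of $r$ for different steps are disjoint, so the pair contributes $O(d(x,y))$ to the integrals in total. Thus $\sum_j\theta_jN(\bu-w-Y_j)=O(B)$. Adding $\|\bz-\bu-\rho\|=O(B)$ gives (S3).
\end{proof}

\section{Choosing the centers}\label{sec:network}
We now treat several demands at once. Demand number $l$ consists of a vector $\rho_l\in\R^V$, a weight $\omega_l\ge0$ and a sign $\varepsilon_l\in\{1,-1\}$. The sign $-1$ will be used for lower bounds. The cost of a base $S$ is
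$$
\mathrm{cost}(S)=\sum_{l=1}^m\omega_l\,N(\rho_l-\varepsilon_lz_S).
$$
We assume that each $N(\rho_l-\varepsilon_lz_S)$ is finite, which depends only on the rank of the matroid.

\begin{theorem}\label{thm:main}
There is an absolute constant $\alpha$ with the following property. Given $m$ demands and opening costs $f\in\R^{\F}$, a deterministic polynomial-time algorithm finds a base $S$ with
$$
f(S)+\frac{\mathrm{cost}(S)}{\alpha m}\le\min_{S^*}\bigl(f(S^*)+\mathrm{cost}(S^*)\bigr).
$$
\end{theorem}

We first handle integer demands. For $y\in\R^\F$, we also write $y$ for the vector on $V$ obtained by summing over each location.

\begin{proposition}\label{prop:layers}
Let $y$ be in the base polytope. Let $Z_1,\dots,Z_R$ be integer vectors on extensions of $V$, with signs $\varepsilon_q$ and weights $\pi_q\ge0$, and put $\Pi_q=\sum_{q'\ge q}\pi_{q'}$. In polynomial time we can find a base $S$ with
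$$
f(S)+\sum_q\pi_qN(Z_q-\varepsilon_qz_S)\le\ip fy+2\sum_q\Pi_qN(Z_q-\varepsilon_qy).
$$
\end{proposition}
\begin{proof}
We build a network in which the facilities flow through layers $R,R-1,\dots,1$. Layer $q$ has vertices $x^{\rm in}$ and $x^{\rm out}$ for each point $x$ of its extension. It also has a \emph{middle arc} for each point $x'$. Every $x^{\rm in}$ has an arc to the tail of this middle arc, and its head has an arc to every $x^{\rm out}$. Both of these arcs have length $d(x,x')$ and cost $\Pi_qd(x,x')$.

If $\varepsilon_q=1$, then the middle arc at $x'$ must carry exactly $Z_q^+(x')$. We inject $Z_q^-(x)$ units at $x^{\rm in}$, remove as many at $x^{\rm out}$, and add a free arc from $x^{\rm in}$ to $x^{\rm out}$. If $\varepsilon_q=-1$, then the middle arc at $x'$ has capacity $Z_q^-(x')$. We inject and remove $Z_q^+(x)$ units, and there is no free arc.

For $x\in V$, the vertex $x^{\rm out}$ of each layer feeds the vertex $x^{\rm in}$ of the next. A source, whose supply is the rank of the matroid, feeds layer $R$. The vertex $x^{\rm out}$ of layer $1$ feeds the terminal arcs of the facilities at $x$, which have costs $f$.

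There is a fractional flow that carries $y$ between any two layers. Inside layer $q$, it follows an optimal plan for $N(Z_q-\varepsilon_qy)$ to the middle arcs and returns the same way. Its cost is the right side of the claim. By Proposition~\ref{prop:flow}, we find an integral flow that costs no more. Let $S$ be its base, let $z^q$ be the vector leaving layer $q$, and let $k_q$ be the total length travelled in layer $q$. Then $N(Z_q-\varepsilon_qz^q)\le k_q$, $\|z^{q+1}-z^q\|\le k_q$ and $z^1=z_S$. So $N(Z_q-\varepsilon_qz_S)\le k_1+\dots+k_q$, and hence $\sum_q\pi_qN(Z_q-\varepsilon_qz_S)\le\sum_q\Pi_qk_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We search by bisection for the optimal value $\Lambda$. The variables are a point $y$ of the base polytope and a nonnegative flow $\eta_l$ for each demand. Let $c_l$ be the traffic of $\eta_l$, let $B_l$ be its cost, and let $w_l=\varepsilon_ly-\rho_l+\mathrm{div}\,\eta_l$. We require that
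$$
w_l\ge0\quad\text{for all }l,\qquad\qquad\ip fy+\sum_l\omega_lB_l\le\Lambda .
$$
Each base of value at most $\Lambda$, with basic optimal flows, gives a feasible point in which every pair $(c_l,w_l)$ is integral. Let $P$ be the convex hull of these points.

Given a point, we first check the constraints above. We then apply Theorem~\ref{thm:structure} to each $(\rho_l,c_l,w_l)$, which is allowed because $y(V)$ is an integer. Any cut separates the point from $P$. So by Proposition~\ref{prop:ellipsoid}, if $P$ is nonempty, we reach a point at which no cut is found. We obtain integer vectors $Z_{l,j}$ and weights $\theta_{l,j}$. Put $\bar B=\sum_l\omega_lB_l$. Since $\|\rho_l+w_l-\varepsilon_ly\|\le B_l$, property (S3) gives
$$
\sum_{l,j}\omega_l\theta_{l,j}N(Z_{l,j}-\varepsilon_ly)\le C\bar B
$$
for a constant $C$. Give $Z_{l,j}$ the weight $\omega_l\theta_{l,j}/(16Cm)$, and list these vectors by decreasing weight. By (S1) we have $\Pi_q\le4m\pi_q$. So Proposition~\ref{prop:layers} gives a base $S$ with
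$$
f(S)+\frac1{16Cm}\sum_{l,j}\omega_l\theta_{l,j}N(Z_{l,j}-\varepsilon_lz_S)\le\ip fy+\frac{\bar B}2 .
$$
By (S2), it follows that $f(S)+\mathrm{cost}(S)/(\alpha m)\le\ip fy+\bar B\le\Lambda$ for a large enough constant $\alpha$.

If some $B_l$ is zero, we use a tiny positive number as $B$ in Theorem~\ref{thm:structure}. The resulting additive error disappears, as does that of the bisection, because the values of all bases have denominators of polynomial length.
\end{proof}

\section{Capacitated clusterings and lotteries}\label{sec:apps}
For a set $X$ of clients, let $\mathbf 1_X\in\Z^V$ count its members at each location.

\begin{theorem}\label{thm:median}
Consider matroid median with opening costs, in which each open facility must serve between $u_0$ and $u$ clients. Given a feasible instance, we can find in polynomial time a feasible solution with
$$
f(S)+\frac1{4\alpha}\sum_jd(j,\sigma(j))\le\min_{(S^*,\sigma^*)}\Bigl(f(S^*)+\sum_jd(j,\sigma^*(j))\Bigr).
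$$
In particular, for $f\ge0$ this is a constant-factor approximation. The same holds if $S$ need only be independent.
\end{theorem}
\begin{proof}
Use two demands. The first is $\mathbf 1_\C/u$, with sign $1$ and weight $u/2$. The second is $-\mathbf 1_\C/u_0$, with sign $-1$ and weight $u_0/2$; we omit it if $u_0=0$. By integrality of flows, $2\,\mathrm{cost}(S)$ is the total cost of two assignments. The first, $\sigma_1$, is a cheapest assignment of all clients with loads at most $u$. The second, $\sigma_2$, is a cheapest assignment of some of the clients with all loads equal to $u_0$. So $\mathrm{cost}(S^*)$ is at most the connection cost of any feasible solution on $S^*$.

Take $S$ from Theorem~\ref{thm:main}, and start from $\sigma=\sigma_1$. While some $i\in S$ has load less than $u_0$, move to $i$ a client $j$ with $\sigma_2(j)=i\ne\sigma(j)$. Each client moves at most once, and no load exceeds $u$. The final connection cost is at most $2\,\mathrm{cost}(S)$. For independent sets, try the truncation of the matroid to each rank.
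\end{proof}

We return to the setting with upper bounds only. Without capacities, a weight on a client can be simulated by copying the client. With capacities this fails, since copies use up capacity. We use one demand for each weight instead.

\begin{proposition}\label{prop:weights}
Suppose that the clients have weights $\omega_j\ge0$, and that the positive weights lie in at most $m$ of the intervals $[2^i,2^{i+1})$. In polynomial time we can find a solution with
$$
f(S)+\frac1{8\alpha m}\sum_j\omega_jd(j,\sigma(j))\le\min_{(S^*,\sigma^*)}\Bigl(f(S^*)+\sum_j\omega_jd(j,\sigma^*(j))\Bigr).
$$
\end{proposition}
\begin{proof}
Let $v_1>v_2>\cdots$ be the left ends of these intervals, and let $X_l$ be the set of clients of weight at least $v_l$. Use the demands $\mathbf 1_{X_l}/u$, with sign $1$ and weights $uv_l/2$. Then $\mathrm{cost}(S)=\frac12\sum_lv_lA_l$, where $A_l$ is the least cost of assigning $X_l$ to $S$. As the $v_l$ are distinct powers of two, this is at most the weighted cost of any assignment to $S$.

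Take $S$ from Theorem~\ref{thm:main}, and give each open facility $u$ slots. Insert the clients by decreasing weight, using shortest augmenting paths. This gives optimal matchings for $X_1\subseteq X_2\subseteq\cdots$ whose sets of used slots are nested. The alternating paths between two consecutive matchings take the clients of $X_l\setminus X_{l-1}$ to the newly used slots, with total length at most $A_l+A_{l-1}$. Assign the clients to those slots, and put the clients of weight zero in any free slots. The weighted cost is at most $\sum_l2v_l(A_l+A_{l-1})\le8\,\mathrm{cost}(S)$.
\end{proof}

\begin{theorem}\label{thm:lottery}
Let the clients be partitioned into groups $\C_1,\dots,\C_m$. Suppose that we are given $y\in[0,1]^\F$ and $t_1,\dots,t_m$, and that some lottery over solutions satisfies
$$
\Pr[i\in S]=y_i\quad\text{for all }i\in\F,\qquad\qquad\bE\sum_{j\in\C_h}d(j,\sigma(j))\le t_h\quad\text{for all }h.
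$$
In polynomial time we can list a lottery over solutions that has the same opening probabilities, and in which group $h$ has expected cost at most $\mu t_h$, where
$$
\mu=O\bigl(\min\{m,\ 1+\log(m\,t_{\max}/t_{\min})\}\bigr).
$$
The same holds if only the numbers $t_h$ are prescribed.
\end{theorem}
\begin{proof}
Write $D_h$ for the cost of group $h$. The desired lottery is a solution of a linear program with one variable for each solution $(S,\sigma)$. By Farkas' lemma, this program is feasible unless there are $f\in\R^\F$ and $\omega\in\R^m_{\ge0}$ such that every solution has
\begin{equation}\label{eq:farkas}
f(S)+\frac1\mu\sum_h\omega_hD_h>\ip fy+\sum_h\omega_ht_h .
\end{equation}
For any $f$ and $\omega$, the target lottery contains a solution with $f(S)+\sum\omega_hD_h\le\ip fy+\sum\omega_ht_h$. So Proposition~\ref{prop:weights} finds a solution that violates (\ref{eq:farkas}) with $\mu=8\alpha m$.

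For the logarithmic bound, assume that $t_{\min}>0$. Raise each weight to at least $\sum_h\omega_ht_h/(m\,t_{\max})$, and then halve all the weights. This does not increase $\sum\omega_ht_h$. The new weights are at least half the old ones, and they lie within a factor $m\,t_{\max}/t_{\min}$ of each other. Proposition~\ref{prop:weights} now gives the second bound on $\mu$.

Run the ellipsoid method on the system (\ref{eq:farkas}), normalized so that the two sides differ by at least $1$, with this procedure as the separation routine. As in \cite{CV}, it produces polynomially many solutions whose constraints are already infeasible. The linear program restricted to those solutions is then feasible, and we solve it. If $y$ is not prescribed, take $f=0$ throughout.
\end{proof}

\end{document}
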